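\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{\textbf{Stability for eigenvalues of composite order in the cohomology of Pure Braid Groups, and Patterson's conjecture over $\mathbb F_q[t]$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bY}{\mathbf Y}
\newcommand{\lgr}{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\maketitle

{\small ABSTRACT. Let the standard generators of the pure braid group act on $\C$ by a root of unity of odd squarefree order $\ell$. The resulting cohomology is governed by a monodromy eigenspace of the Milnor fibre of the braid arrangement. We find the optimal vanishing slope, $1-2/\ell$, for its isotypic components of bounded Durfee size. When $\ell$ is a product of two primes we compute the hook components up to the slope $1-1/\ell$: they vanish, or they are a shifted copy of the untwisted cohomology. For large $q$, this bounds the sum of Gauss sums of order $\ell$ over the primes of $\F_q[t]$ with the expected exponent $1/2+1/\ell$. For two prime factors it gives Patterson's asymptotic formula, with a power saving.}

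\section{Introduction}

Let $\bY_n\subset\C^n$ be the complement of the braid arrangement. It is a $K(\pi,1)$ for the pure braid group, and its quotient by the symmetric group $\Sigma_n$ is a $K(\pi,1)$ for the braid group. Fix an odd integer $\ell\ge3$ and a primitive $\ell$-th root of unity $\xi$. Let $L$ be the rank one local system on $\bY_n/\Sigma_n$ on which each standard generator acts by $-\xi$. On $\bY_n$ its monodromy around every hyperplane is $\tau=\xi^2$, again of order $\ell$, and $H^*(\bY_n,L)$ is a $\Sigma_n$-module.

If $F_n=\{\prod_{i<j}(z_i-z_j)=1\}$ is the Milnor fibre, then
$$
H^i(\bY_n,L)\simeq H^i(F_n,\C)_\tau\oplus H^{i-1}(F_n,\C)_\tau ,
$$
where the subscript denotes the eigenspace of the monodromy. (Some conventions replace $\xi$ by $\xi^{-1}$. This does not affect our statements.)

Settepanella \cite{Set} proved that the monodromy is trivial in degrees below about $n/3$, and Miller and Tosteson \cite{MT} related this to representation stability. Beyond that range the eigenspaces were computed for small $n$ (see \cite{Den}, \cite{DL}). The invariant part is known for all $n$ (see \cite{DPS}). It vanishes unless
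$$
n=k\ell+e,\qquad e\in\{0,1\},
$$
and in that case it begins in degree $k(\ell-2)$ with a single class $\eta=\eta_n$. One would like to know where the rest of the eigenspace begins, and what it is.

The centre of the braid group forces the cohomology to vanish unless $\ell$ divides $n(n-1)$. Building on \cite{ES}, Ma \cite{Ma} deduced from this a vanishing line of slope $1-2^{\omega}/\ell$, where $\omega$ is the number of prime factors of $\ell$. This is sharp for prime powers. For composite $\ell$ the congruence has extra solutions, and the optimal slope was left open. For prime powers, Ma also observed numerically that the hook components seem to stabilize to the untwisted ones. He asked whether there is a Frobenius equivariant isomorphism behind this.

Our aim is to treat composite $\ell$. Denote by $V_\lambda$ the irreducible $\Sigma_n$-module of a partition $\lambda$.

\begin{thm}\label{teor:van}
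Let $\ell$ be odd and squarefree, and let $\lambda_{r+1}\le r$. Then $V_\lambda$ does not occur in $H^i(\bY_n,L)$ for
$$
i<\Big(1-\frac2\ell\Big)n-(2r)^{(\ell+1)/2}.
$$
\end{thm}

The class $\eta$ shows that the slope is optimal. For hooks, that is for $r=1$, we can go past this line.

\begin{thm}\label{teor:stab}
Let $\ell$ be odd and squarefree, with at most two prime factors. Let $\lambda$ be a hook and $i<(1-1/\ell)n-2^\ell$. If $n\not\equiv0,1\pmod\ell$, then $V_\lambda$ does not occur in $H^i(\bY_n,L)$. If $n=k\ell+e$ with $e\in\{0,1\}$, then
$$
\eta\,\cup\ :\ H^{i-k(\ell-2)}(\bY_n,\C)\lgr H^i(\bY_n,L)
$$
is an isomorphism on the $\lambda$-isotypic components.
\end{thm}

This slope is optimal too. For $2\ell\mid n$ the sign representation occurs in $H^{(1-1/\ell)n}(\bY_n,L)$, while it never occurs in $H^*(\bY_n,\C)$ for $n\ge2$.

Hooks are the representations which detect prime polynomials. Let $q$ be an odd prime power, $\rho$ a character of $\F_q^\times$ of order $\ell$, and $\psi$ a nontrivial additive character. For $f\in\F_q[t]$ monic of degree $n$ put
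$$
g(f)=\sum_{a=a_0+\dots+a_{n-1}t^{n-1}}\rho(\Res(f,a))\,\psi(a_{n-1}),
\qquad \gamma=\sum_{c\in\F_q^\times}\rho(c)\psi(c),
$$
and let $G_n=\sum g(P)/q^{n/2}$, the sum being over the monic primes $P$ of degree $n$.

Patterson \cite{Pat} conjectured that normalized cubic Gauss sums at the primes of norm at most $X$ have a sum of size $X^{5/6}/\log X$. This was proved in \cite{DR} under GRH, and an unconditional proof is given in the preprint \cite{OAI}. For the quartic case see \cite{DDHL}. Over $\F_q[t]$, with $X=q^n$, Ma \cite{Ma} obtained the exponent $1/2+2^{\omega-1}/\ell$, with improvements for particular orders: $1/2+2/25$ for $\ell=15$ and $1/2+1/35+\varepsilon$ for $\ell=105$. He suggested that the true exponent is $1/2+1/\ell$.

\begin{thm}\label{teor:gauss}
Let $\ell\geq 3$ be odd and squarefree.

(i) One has $\displaystyle |G_n|\le\frac{4^n}{n}\,q^{(\frac12+\frac1\ell)n+2^{\ell-1}}$.

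(ii) Suppose that $\ell$ has at most two prime factors. Put $m_n=\gamma^eq^{n/2+k}$ if $n=k\ell+e$ with $e\in\{0,1\}$, and $m_n=0$ otherwise. Then
$$
\Big|G_n-\frac{m_n}{n}\Big|\le\frac{4^n}{n}\,q^{(\frac12+\frac1{2\ell})n+2^{\ell-1}} .
$$
\end{thm}

So, for $\ell=15,21,33,35,\dots$ and each fixed $q>4^{2\ell}$, we have $G_n\sim X^{1/2+1/\ell}/\log_qX$ along the multiples of $\ell$, with a power saving. Passing to a character of order $2\ell$ multiplies $G_n$ by a number of modulus one. Hence (i) covers every squarefree order greater than $2$. The prime case is included in the statements because the proofs do not distinguish it.

The proofs do not use the centre. We identify Salvetti's complex with the cobar complex of a quantum shuffle algebra, as in \cite{ETW}, and we filter it. Kharchenko's PBW theorem \cite{Kh} gives theorem \ref{teor:van}. For composite $\ell$ this filtration produces many periodic families with the same slope as $\eta$. The main point is to show that they all disappear. To do so we split the algebra according to the slopes of lattice paths, in the manner of Harder and Narasimhan (see \cite{Rei}), and we order words by their run lengths, as in the study of Feigin's homomorphism (see \cite{Ber}). The use of PBW filtrations to bound cohomology is standard (see \cite{MPSW}).

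We do not obtain the asymptotic formula when $\ell$ has three or more prime factors. The obstacle is described in the last remark.

\section{Salvetti's Complex}

Let $V$ be a super vector space with a finite homogeneous basis, whose elements we call \emph{letters}. The \emph{degree} of a word $w$ records how many times each letter occurs. Its \emph{weight} $|w|$ is its length, and $p(w)$ is its parity. Put
$$
\chi(v,w)=(-1)^{p(v)p(w)}\,\xi^{|v||w|}.
$$
Let $\mathcal C$ be the category of vector spaces graded by the degree, braided by $\chi$.

The \emph{shuffle algebra} $S=S(V)$ has the words as a basis. The product of two words is the sum of their shuffles, with a factor $\chi(c,c')$ each time a letter $c'$ of the second word passes a letter $c$ of the first. With the deconcatenation coproduct, $S$ is a Hopf algebra in $\mathcal C$.

A cell of dimension $n-i$ in Salvetti's complex for the braid group \cite{Sal} is a decomposition of $n$ into $i$ blocks. Its boundary is an alternating sum over minimal coset representatives, that is over shuffles. With coefficients in $L\otimes V^{\otimes n}$, this is the weight $n$ part of the standard complex for $\Ext_S(\C,\C)$. One has the following (see \cite{ETW}).

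\begin{prop}\label{prop:etw}
There is an isomorphism
$$
E^i_n:=\Ext^i_S(\C,\C)_n\simeq H_{n-i}(\bY_n,L)\otimes_{\Sigma_n}V^{\otimes n}.
$$
The product of $E$, given by concatenation of cochains, corresponds to juxtaposition of configurations.
\end{prop}

For a single even letter $x$, the algebra $S(x)$ has basis $x^{(a)}$, $a\ge0$, and its structure constants are Gaussian binomial coefficients. As an algebra it is $\C[x]/(x^\ell)\otimes\C[x^{(\ell)}]$, so
\begin{equation}\label{eq:one}
\Ext_{S(x)}(\C,\C)=\Lambda[x^*]\otimes\C[z]\otimes\Lambda[\zeta],
\end{equation}
where $x^*$, $z$, $\zeta$ have bidegrees $(i,n)=(1,1)$, $(2,\ell)$, $(1,\ell)$. This is the result of \cite{DPS} quoted above, and $\eta_{k\ell+e}$ is dual to $(x^*)^ez^k$. For $k\ge1$ the invariant cohomology is spanned by $\eta$ and $\eta\cup\theta$, where $\theta$ generates $H^1(\bY_n,\C)^{\Sigma_n}$. The same computation for an odd letter, with $2\ell$ in place of $\ell$, gives the sign representations mentioned in the introduction.

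For hooks we take $V=\C x\oplus\C y$, with $x$ even and $y$ odd. If $H$ is a $\Sigma_n$-module and $n=a+b$, let $H_{a,b}$ be the subspace where $\Sigma_a\times\Sigma_b$ acts by $1\otimes\mathrm{sgn}$. By Pieri's rule it detects exactly the hooks $(a,1^b)$ and $(a+1,1^{b-1})$. The part $E^i_{a,b}$ of degree $(a,b)$ is dual to $H^{n-i}(\bY_n,L)_{a,b}$.

\section{Two filtrations for the complex}

For a connected graded algebra $A$ put
$$
P_A=\sum_{i,n}\dim\Ext^i_A(\C,\C)_n\,s^it^n,
$$
and write $\preceq$ for the coefficientwise order. If $A$ has a multiplicative filtration which is finite in each weight, then $P_A\preceq P_{\gr A}$. The Ext algebra of a tensor product twisted by a bicharacter is the twisted tensor product of the Ext algebras \cite{BO}.

We use Kharchenko's theorem in the following form \cite{Kh}. Let $G$ be a Hopf algebra in $\mathcal C$ which is generated by homogeneous primitive elements, and graded by the number of occurrences of each generator. Then there is a totally ordered set $\mathcal U$ of iterated braided commutators $u$ of the generators, with \emph{heights} $h_u\ge2$, such that:
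\begin{itemize}
\item $h_u$ is either infinite or equal to the order of $\chi(u,u)$;
\item the ordered monomials with exponents less than the heights form a basis of $G$;
\item the elements $uv-\chi(u,v)vu$ for $v<u$, and $u^{h_u}$ for $h_u<\infty$, are combinations of monomials in elements smaller than $u$.
\end{itemize}

\begin{lemma}\label{lem:pbw}
Let $H$ be a connected Hopf algebra in $\mathcal C$ with finite dimensional weight spaces $H_m$. There is a set $\mathcal U$ of homogeneous elements of an associated graded algebra, at most $\dim H_m$ of them of weight $m$, with heights $h_u$ equal to $\infty$ or to the order of $\chi(u,u)\neq1$, such that
\begin{equation}\label{eq:pbw}
P_H\preceq\prod_{u\in\mathcal U}(1+st^{|u|})\prod_{h_u<\infty}\big(1-s^2t^{h_u|u|}\big)^{-1}.
\end{equation}
Moreover, let $w_1,\dots,w_r$ be a basis of the first nonzero space $H_m$ with $m>0$. Suppose that the $w_i$ have the same degree, and that $\chi(w_i,w_i)$ has order $h\geq2$. Suppose also that there are real numbers $\omega_1,\dots,\omega_r$ such that, for each $i$,
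\begin{equation}\label{eq:star}
w_i^h\notin\mathrm{span}\big\{w_{i_1}\cdots w_{i_h}\ :\ (i_1,\dots,i_h)\ne(i,\dots,i),\ \textstyle\sum_j\omega_{i_j}\le h\omega_i\big\}.
\end{equation}
Then $\mathcal U$ can be chosen so that all its elements of weight $m$ have infinite height.
\end{lemma}

\textbf{Proof:} Choose a minimal set of homogeneous algebra generators of $H$. In the second case let it contain the $w_i$, and put $\omega=0$ on the other generators. The \emph{content} of a monomial in the generators is the number of occurrences of each of them. We order contents as follows: more factors is smaller; for the same number of factors, a smaller sum of the $\omega$ is smaller; ties are broken lexicographically. This order is compatible with addition.

Filter $H$ by the spans of the monomials of content at most a given one. For a generator $w$, the terms of $\Delta w-w\otimes1-1\otimes w$ have at least two factors, so they are smaller than $w$. Hence the filtration is a Hopf filtration, and $G=\gr H$ satisfies the hypotheses of Kharchenko's theorem.

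Now filter $G$ by the exponents of the PBW monomials, compared at the largest $u$ where they differ. By the third property this filtration is multiplicative. Its graded algebra is a twisted tensor product of the algebras $\C[u]/(u^{h_u})$, or $\C[u]$ when $h_u=\infty$. This gives (\ref{eq:pbw}).

In the second case, the elements of $\mathcal U$ of weight $m$ are the classes of the $w_i$. A monomial of weight $hm$ has at most $h$ factors, and if it has $h$ then they are among the $w_j$. So (\ref{eq:star}) says that $w_i^h\ne0$ in $G$. No monomial in the other elements of $\mathcal U$ has the content of $w_i^h$, since a commutator involving only $w_i$ and having $h$ or fewer factors is a multiple of a power of $w_i$, and so is not in $\mathcal U$. Hence the height of $w_i$ is infinite. $\qed$\\

We shall read (\ref{eq:pbw}) in the following way. Suppose that $h_u|u|\ge W$ for all $u$. Then the right hand side contains $s^it^n$ only if
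\begin{equation}\label{eq:line}
i\le 2n/W+\sharp\{u:|u|<W/2\}.
\end{equation}

Let now $\ell$ be squarefree. The order of $\xi^{|u|^2}$ is $\ell/\gcd(\ell,|u|)$, and $\ell$ is odd. Therefore a finite height satisfies
\begin{equation}\label{eq:lcm}
h_u|u|=\begin{cases}\mathrm{lcm}(\ell,|u|)&\text{if $u$ is even,}\\ 2\,\mathrm{lcm}(\ell,|u|)&\text{if $u$ is odd.}\end{cases}
\end{equation}
We call a degree \emph{critical} if it is even and its weight is a proper divisor of $\ell$. By (\ref{eq:lcm}), $h_u|u|\geq\ell$ always, and $h_u|u|\ge2\ell$ unless the degree of $u$ is critical.\\

For the second filtration let $V=\C x\oplus\C y$. Draw a word as a lattice path, with steps $x=(1,0)$ and $y=(0,1)$. Let $\beta=(a,b)$ be a primitive vector with $a,b\ge0$. Call a word a \emph{$\beta$-word} if its degree is a multiple of $\beta$ and every prefix, of degree $(a',b')$ say, has $ba'-ab'\ge0$. Let $S_\beta$ be the span of the $\beta$-words.

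Every point of a shuffle of two paths is a sum of a point of each. Hence $S_\beta$ is a subalgebra. It is also a Hopf algebra in $\mathcal C$, if we keep only those terms of the deconcatenation whose first factor has degree in $\Z\beta$. Indeed, these are the terms where $ba'-ab'$ takes its least possible value, so selecting them is multiplicative. Notice that $S_{(1,0)}=S(x)$.

\begin{lemma}\label{lem:rays}
The algebra $S$ has a filtration whose graded algebra is a twisted tensor product of the $S_\beta$. If $C$ is the cohomology of the cone of multiplication by $z$ on the standard complex of $S$, then
$$
\sum_{i,n}\dim C^i_n\,s^it^n\preceq(1+st)(1+st^\ell)\prod_{\beta\ne(1,0)}P_{S_\beta}.
$$
\end{lemma}

\textbf{Proof:} Let $\Pi(w)$ be the least concave polygon lying above the path $w$. Cutting $w$ at the vertices of $\Pi(w)$ writes it, in a unique way, as a concatenation of $\beta$-words of strictly decreasing slopes.

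The polygon of a shuffle of $v$ and $w$ lies weakly below the Minkowski sum $\Pi(v)+\Pi(w)$. Equality holds if and only if the shuffle passes through all the vertices of the sum. This means that it is a concatenation, over $\beta$, of shuffles of the $\beta$-factors of $v$ and $w$. Moving factors of different slopes past each other contributes only values of $\chi$. This proves the first statement.

Filter the standard complex by the area under the sum of the polygons of the blocks. The class $z$ has a representative involving only the letter $x$. So in each degree multiplication by $z$ is a filtered map, up to a shift. On the first page it is multiplication by $z$ on the factor (\ref{eq:one}), up to nonzero scalars. Its cone on that factor has cohomology $\Lambda[x^*,\zeta]$. $\qed$

\section{Preparation for the Main Theorem}

The first lemma removes the unwanted periodic families.

\begin{lemma}\label{lem:string}
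Let $\beta=(a,b)$ be primitive and critical, with $a,b\ge1$, and put $h=\ell/(a+b)$. Then the $\beta$-words $w_1,\dots,w_r$ of degree $\beta$ satisfy (\ref{eq:star}) in $S_\beta$, for suitable $\omega_i$.
\end{lemma}

\textbf{Proof:} Each $w_i$ begins with $x$. For a word $w=x^{\nu_1}y^{\nu_2}x^{\nu_3}\cdots$ let $\nu(w)=(\nu_1,\nu_2,\dots)$ be its sequence of run lengths, completed by zeros. It determines $w$. We order these sequences lexicographically.

Consider a shuffle $v$ of $w_{i_1},\dots,w_{i_h}$. Its first run is no longer than the sum of their first runs, and equality holds only if it uses up all of them. If it does, the same applies to the second runs, and so on. Hence
\begin{equation}\label{eq:nu}
\nu(v)\le\nu(w_{i_1})+\dots+\nu(w_{i_h}),
\end{equation}
with equality exactly when the words are shuffled run by run. The coefficient of this extreme word in the product is therefore a root of unity times a product of Gaussian multinomial coefficients, one for each run, evaluated at $\xi$ or at $-\xi$. Every run has length at most $h\max(a,b)<\ell$. So this coefficient is not zero.

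Let $g_i$ be the linear form on $S_\beta$ given by the coefficient of the word with $\nu=h\,\nu(w_i)$. We have just seen that $g_i(w_i^h)\ne0$. Choose a real linear form $\mu$ which is strictly increasing on the finite set of all sums appearing on the right of (\ref{eq:nu}). For a small $\varepsilon>0$ put
$$
\omega_i=\mu(\nu(w_i))+\varepsilon\,\|\nu(w_i)\|^2 ,
$$
where the norm is Euclidean.

Suppose that $g_i(w_{i_1}\cdots w_{i_h})\ne0$ and $(i_1,\dots,i_h)\ne(i,\dots,i)$. By (\ref{eq:nu}) we have $\sum_j\nu(w_{i_j})\ge h\,\nu(w_i)$. If the inequality is strict, then $\sum_j\omega_{i_j}>h\omega_i$ because $\varepsilon$ is small. If it is an equality, the same holds because $\|\cdot\|^2$ is strictly convex. Thus $g_i$ vanishes on the span in (\ref{eq:star}). $\qed$

\begin{prop}\label{prop:period}
Let $\ell$ be odd and squarefree, with at most two prime factors. If $n=a+b$ and $i>n/\ell+2^\ell$, then multiplication by $z$ is an isomorphism
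$$
E^i_{a,b}\lgr E^{i+2}_{a+\ell,b}.
$$
\end{prop}

\textbf{Proof:} Apply lemma \ref{lem:pbw} to each $S_\beta$ with $\beta\ne(1,0)$. For $\beta=(0,1)$ no multiple of $\beta$ is critical, since an even degree has even weight. For the other $\beta$, a critical multiple has weight greater than $1$. This weight is a proper divisor of $\ell$, so it is prime, and the multiple is $\beta$ itself. By lemma \ref{lem:string} we can take the elements of degree $\beta$ to have infinite height.

Hence $h_u|u|\ge2\ell$ for all $u$ and all $\beta\ne(1,0)$. Counting $x^*$ as well, the number of exterior generators of weight less than $\ell$ is at most the number of nonempty words of such weight, which is less than $2^\ell$. Lemma \ref{lem:rays} and (\ref{eq:line}) give $C^i_n=0$ for $i>n/\ell+2^\ell$. We conclude by the exact sequence
$$
C^{i+1}_{n+\ell}\lgr E^i_n\stackrel{z}{\lgr}E^{i+2}_{n+\ell}\lgr C^{i+2}_{n+\ell}.\qquad\qed
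$$

It remains to compute the limit under $z$. We first recall the untwisted cohomology (see \cite{Bri}, \cite{LS}). The space $H^*(\bY_n,\C)$ is a direct sum over the set partitions of $\{1,\dots,n\}$. Each summand is the tensor product of the top groups $H^{t-1}(\bY_t,\C)$ of the blocks. The group $H^{t-1}(\bY_t,\C)$ is the regular representation of $\Sigma_{t-1}$. As a $\Sigma_t$-module, it contains the trivial representation only for $t\le2$, and the sign representation only for $t=1$.

Call the first $a$ points \emph{free} and the other $b=n-a$ points \emph{marked}. Let $Z$ be the fibre of $\bY_n/\Sigma_a\to\bY_b$. It is the space of $a$ unordered points in the plane with $b$ punctures.

\begin{lemma}\label{lem:untw}
(i) One has $H^j(\bY_n,\C)_{a,b}=0$ for $j<b-1$.

(ii) For $a\ge j+1$, adding free points induces isomorphisms on $H^j(\bY_n,\C)_{a,b}$.

(iii) For $a\ge j+1$, the dimension of $H^j(Z,\C)$ is the coefficient of $t^j$ in $(1+t)(1-t)^{-b}$.
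\end{lemma}

\textbf{Proof:} In (i), a block made only of marked points must be a singleton, and there is at most one such block. Any other block has degree at least the number of its marked points.

In a $\Sigma_a$-invariant class, a block made only of free points has size at most $2$. Size $2$ occurs at most once, because such a block has odd degree. Any other block has degree at least the number of its free points. So at most $j+1$ free points lie in nontrivial blocks, and (ii) follows.

The cohomology of $Z$ has the same decomposition, with at most one marked point in each block. A block with one marked point and $t$ free points contributes one invariant, of degree $t$. This gives (iii). $\qed$

\begin{prop}\label{prop:limit}
Let $\ell\geq3$ be odd. Fix $b\ge0$ and $J\ge0$, and let $a$ be large enough. If $n\not\equiv0,1\pmod\ell$, then $H^i(\bY_n/\Sigma_a,L)=0$ for $i\le(1-2/\ell)n+J$. If $n=k\ell+e$ with $e\in\{0,1\}$, then
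$$
\eta\,\cup\ :\ H^j(\bY_n/\Sigma_a,\C)\lgr H^{k(\ell-2)+j}(\bY_n/\Sigma_a,L)
$$
is an isomorphism for all integers $j\le J$.
\end{prop}

\textbf{Proof:} By comparing Leray spectral sequences over $\bY_b$, it is enough to prove the same statements for the fibre $Z$, with $J+1$ in place of $J$. We bound the dimension of the twisted cohomology of $Z$, and then show that $\eta\,\cup$ is injective.

\emph{The upper bound.} By \cite{SV},
$$
H_{a-i}(Z,L)\simeq\Ext^i_{S(x)}(\C,M^{\otimes b})_n .
$$
Here $M$ is the Verma module attached to a marked point. It has a basis $y_0,y_1,\dots$, with $y_m$ of weight $m+1$, and $x$ lowers the weight by
$$
x\,y_m=(1+\xi+\dots+\xi^{m-1})(1-\xi^{m+1})\,y_{m-1}.
$$
Let $A=\C[x]/(x^\ell)$, a Hopf subalgebra of $S(x)$. Let $\Omega^{-m}$ be the $m$-th cosyzygy of its trivial module. Then $\Omega^{-2r}$ is one dimensional, in weight $r\ell$, and $\Omega^{-2r-1}$ is a Jordan block with weights $r\ell+1,\dots,r\ell+\ell-1$. Since $xy_m=0$ exactly for $m\equiv0,-1\pmod\ell$, we have
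$$
M|_A=\bigoplus_{m\ge1}\Omega^{-m}.
$$
So, up to injective summands, $M^{\otimes b}$ is the sum of the modules $\Omega^{-(m_1+\dots+m_b)}$ over all $m_1,\dots,m_b\ge1$. For $i\ge1$ each of them contributes one dimension to $\Ext^i_A$. This contribution lies in weight $k\ell+e$, where $2k+e=i+\sum m_r$ and $e\in\{0,1\}$.

Since $S(x)=A\otimes\C[x^{(\ell)}]$ as an algebra, there is an exact sequence
$$
\Ext^{i-1}_A(\C,M^{\otimes b})_{n-\ell}\to\Ext^i_{S(x)}(\C,M^{\otimes b})_n\to\Ext^i_A(\C,M^{\otimes b})_n .
$$
Let $i\ge2$. This covers all the degrees we need, when $a$ is large. The middle term vanishes unless $n=k\ell+e$ with $e\in\{0,1\}$. In that case the right term contributes in the homological degrees
$$
a-i=k(\ell-2)+\textstyle\sum_r(m_r-1),
$$
and the left term contributes in these degrees plus one. Hence $\dim H^{k(\ell-2)+j}(Z,L)$ is at most the coefficient of $t^j$ in $(1+t)(1-t)^{-b}$. By lemma \ref{lem:untw}, that coefficient is $\dim H^j(Z,\C)$.

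\emph{Injectivity.} Put $r=k-b$; we may assume $r\ge2j$. Let $Z'$ be the space of $r$ ordered points in a large disc, distinct from each other and from the marked points. Insert a small cluster of $\ell$ free points at each of these $r$ points. Insert a small cluster of $\ell-1$ free points around each marked point. If $e=1$, add one fixed free point outside the disc. After replacing the spaces by compact deformation retracts, this defines a map
$$
\phi:Z'\times K\lgr Z,
$$
where $K$ is the space of the shapes of the $k$ clusters. It is homotopy equivalent to a finite cover of $(\bY_\ell/\Sigma_\ell)^k$.

Every cluster has $\ell$ points and $\tau^\ell=1$, so $\phi^*L$ is trivial along $Z'$. The class $\phi^*\eta$ is pulled back from the product of $(\bY_\ell/\Sigma_\ell)^k$ with the space of positions of the clusters. By (\ref{eq:one}) the first factor has no twisted cohomology below degree $k(\ell-2)$, and $(x^*)^ez^k\ne0$. Therefore $\phi^*\eta=1\otimes\eta_K$ with $\eta_K\ne0$. For $\alpha\in H^j(Z,\C)$, one K\"unneth component of $\phi^*(\eta\cup\alpha)$ is then $\pm\,\alpha|_{Z'}\otimes\eta_K$. So it suffices to show that $\alpha\ne0$ implies $\alpha|_{Z'}\ne0$.

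Write $\alpha$ as a $\Sigma_a$-invariant polynomial in the classes $d\log(z_u-z_v)$. Decompose it as $\alpha=\sum_I\alpha_I$, where $I$ is the set of free points lying in nontrivial blocks. Let $m\le2j$ be the largest size of a set $I$ with $\alpha_I\ne0$. On $Z'$, the class $d\log(z_u-z_v)$ becomes the analogous class for the centres of the two clusters, or zero. Consider the component of $\alpha|_{Z'}$ which involves exactly the first $m$ centres. It comes only from the $\ell^m$ sets $I$ having one point in each of these clusters. By invariance it equals $\ell^m\alpha_{\{1,\dots,m\}}$, which is not zero. $\qed$

\section{Proof of the Main Theorem}

\textbf{Proof of theorem \ref{teor:van}.} Take $V$ with $r$ even and $r$ odd letters. By \cite{BR}, $V_\lambda$ occurs in $V^{\otimes n}$ when $\lambda_{r+1}\le r$. Apply lemma \ref{lem:pbw} to $S(V)$. By (\ref{eq:lcm}) we can take $W=\ell$ in (\ref{eq:line}). There are fewer than $(2r)^{(\ell+1)/2}$ nonempty words of weight less than $\ell/2$. So $E^i_n=0$ for $i>2n/\ell+(2r)^{(\ell+1)/2}$, and we conclude by proposition \ref{prop:etw}. $\qed$\\

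\textbf{Proof of theorem \ref{teor:stab}.} It is enough to prove the statements for the subspaces $H_{a,b}$, for each $a+b=n$. The hypothesis on $i$ says that $n-i>n/\ell+2^\ell$. This inequality is preserved when we replace $(i,n)$ by $(i+\ell-2,n+\ell)$. So by proposition \ref{prop:period} the maps dual to multiplication by $z$ give isomorphisms
\begin{equation}\label{eq:lim}
H^{i+m(\ell-2)}(\bY_{n+m\ell},L)_{a+m\ell,b}\lgr H^i(\bY_n,L)_{a,b}
\end{equation}
for all $m\ge0$. If $n\not\equiv0,1\pmod\ell$, the left side vanishes for large $m$ by proposition \ref{prop:limit}.

Let now $n=k\ell+e$ and $j=i-k(\ell-2)$. The hypothesis gives $j<k-1$. For large $m$, proposition \ref{prop:limit} identifies the left side of (\ref{eq:lim}) with $H^j(\bY_{n+m\ell},\C)_{a+m\ell,b}$.

If $a\le j$, then $b>j+1$. By lemma \ref{lem:untw}(i), both $H^i(\bY_n,L)_{a,b}$ and $H^j(\bY_n,\C)_{a,b}$ vanish.

Suppose $a\ge j+1$. The map dual to $z$ is restriction along the juxtaposition map, followed by evaluation on the cycle $z$. By (\ref{eq:one}), juxtaposition pulls $\eta_{n+\ell}$ back to a nonzero multiple of $\eta_\ell\otimes\eta_n$. So (\ref{eq:lim}) sends $\eta_{n+m\ell}\cup\alpha$ to a nonzero multiple of $\eta_n\cup\alpha'$, where $\alpha'$ is the restriction of $\alpha$ to $\bY_n$. By lemma \ref{lem:untw}(ii), the map $\alpha\mapsto\alpha'$ is bijective. Hence so is $\eta_n\cup$. $\qed$\\

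We finally pass to finite fields.\\

\textbf{Proof of theorem \ref{teor:gauss}.} Let $\rho_2$ be the quadratic character of $\F_q^\times$. Since $\ell$ is odd, $\rho(-1)=1$. If $P^2\mid f$ for some prime $P$, then summing over the translates of $a$ by multiples of $f/P$ gives $g(f)=0$.

If $f$ is squarefree, then $a_{n-1}$ is the trace of $a/f'$ in $\F_q[t]/(f)$. Substitute $af'$ for $a$ and use the Hasse--Davenport relation on each residue field. With Stickelberger's formula for $\rho_2(\disc f)$ we get
\begin{equation}\label{eq:disc}
g(f)=\rho(\disc f)\prod_{P\mid f}(-1)^{\deg P-1}\gamma^{\deg P}=\gamma^n\,(\rho\rho_2)(\disc f).
\end{equation}
The same computation shows that replacing $\rho$ by $\rho\rho_2$ multiplies $g(P)$ by a number of modulus one depending only on $n$, as claimed in the introduction.

Let $\mathcal L$ be the dual of the Kummer sheaf of $(\rho\rho_2)(\disc f)$ on $\bY_n/\Sigma_n$. The space $\bY_n$ has a compactification over $\Z$ with a relative normal crossing boundary, and $\mathcal L$ is tame. So the geometric \'etale cohomology $H^i=H^i(\bY_n,\mathcal L)$ is identified with $H^i(\bY_n,L)$, for a suitable $\xi$. The identification respects the action of $\Sigma_n$ and cup products with untwisted classes (see \cite{SGA}, and \cite[\S7]{EVW} for this type of comparison).

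The indicator function of the $n$-cycles is $\frac1n\sum_b(-1)^b\chi_{(n-b,1^b)}$. The trace formula and Poincar\'e duality give, as in \cite{Ma},
\begin{equation}\label{eq:trace}
G_n=\frac{\gamma^nq^{n/2}}{n}\sum_{i}\sum_{b=0}^{n-1}(-1)^{i+b}\,
\tr\big(\mathrm{Fr}^{-1}\mid\Hom_{\Sigma_n}(V_{(n-b,1^b)},H^i)\big).
\end{equation}
Here $|\gamma^nq^{n/2}|=q^n$. By \cite{Del}, the eigenvalues of $\mathrm{Fr}$ on $H^i$ have modulus at least $q^{i/2}$. Salvetti's complex has $2^{n-1}$ cells, and the dimensions of the hooks add up to $2^{n-1}$. Therefore, for any real $I$,
\begin{equation}\label{eq:tail}
\text{the terms with }i\ge I\text{ contribute at most }\frac{4^{n-1}}{n}\,q^{n-I/2}.
\end{equation}
Part (i) follows from theorem \ref{teor:van} with $r=1$, taking $I=(1-2/\ell)n-2^\ell$.

For (ii) take $I=(1-1/\ell)n-2^\ell$. If $n\not\equiv0,1\pmod\ell$, theorem \ref{teor:stab} and (\ref{eq:tail}) give the result. Let $n=k\ell+e$ with $e\in\{0,1\}$. If $k(\ell-2)\ge I$, then all the terms have $i\geq I$ and
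$$
|m_n|=q^{n-k(\ell-2)/2}\le q^{n-I/2},
$$
so we are done again.

Assume then that $k(\ell-2)<I$. Frobenius acts on $\eta$ by a scalar, which we write as $(-1)^{k(\ell-2)}/\kappa$. It acts on $H^j(\bY_n,\C)$ by $q^j$. Let $c$ be an $n$-cycle. By theorem \ref{teor:stab}, the terms of (\ref{eq:trace}) with $i<I$ add up to
$$
\frac{\gamma^nq^{n/2}\kappa}{n}\sum_{0\le j<I-k(\ell-2)}(-q)^{-j}\,\tr\big(c\mid H^j(\bY_n,\C)\big).
$$
The complete sum $\sum_j(-q)^{-j}\tr(c\mid H^j(\bY_n,\C))$ is $nq^{-n}$ times the number of primes of degree $n$. So it equals $\sum_{d\mid n}\mu(n/d)q^{d-n}$ for every $q$, where $\mu$ is the M\"obius function. Hence the traces vanish for $0<j<n/2$. In our range $j<k<n/2$, so the truncated sum is $1$.

It remains to check that $\gamma^n\kappa=\gamma^eq^k$. The invariant cohomology is spanned by $\eta$ and $\eta\cup\theta$. The trace formula and (\ref{eq:disc}) thus give
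\begin{equation}\label{eq:all}
\sum_{\deg f=n}g(f)=\gamma^n\kappa\,q^n(1-q^{-1}).
\end{equation}
The left side is a coefficient of Kubota's series (see \cite{Hof}), and we compute it directly. In the definition of $g(f)$ write $a=c\,a'$, with $c\in\F_q^\times$ and $a'$ monic. Then
$$
\rho(\Res(f,a))=\rho(c)^n\rho(\Res(a',f)).
$$
As a function of $f$, the last factor is a Dirichlet character modulo $a'$, and $\deg a'<n$. Its sum over $f$ vanishes unless $a'=w^\ell$ for a monic $w$. In that case the sum is $q^n\prod_{P\mid w}(1-q^{-\deg P})$. The sum of these products over the monic $w$ of degree $m$ is $1$ for $m=0$, and $q^m-q^{m-1}$ for $m\ge1$.

If $e=0$, then $m<k$ and $a_{n-1}=0$. The sum over $c$ is $q-1$, and we get $(q-1)q^{n+k-1}$. If $e=1$, the sum over $c$ vanishes unless $m=k$, when it equals $\gamma$. In both cases (\ref{eq:all}) equals $\gamma^eq^{n+k}(1-q^{-1})$, as required. $\qed$

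\begin{rem}
The hypothesis on the number of prime factors is used only in proposition \ref{prop:period}. It ensures that each ray $\beta\neq(1,0)$ carries at most one critical degree, namely the lowest one.

With three prime factors a ray can carry several critical degrees. The absence of nilpotent elements, which is what lies behind lemma \ref{lem:string}, is then not enough. For distinct primes $p$ and $p'$, the cusp $\C[t^p,t^{p'}]$ is a Hopf algebra for a braiding of order $pp'$ (see \cite{GZ}). It has no zero divisors, and yet it has periodic cohomology of slope $2/pp'$. We have not been able to exclude such subalgebras of $S_\beta$. For these $\ell$ we therefore prove only theorem \ref{teor:van} and the upper bound in theorem \ref{teor:gauss}.
\end{rem}

\end{document}
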